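\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{question}{Question}[section]

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\dmu}{\,\mathrm d\mu}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title{Hurwitz constants of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field with degree $d$ and discriminant $\Delta_K$. By Minkowski's theorem the Hurwitz constant of $K$ is at most $|\Delta_K|^{1/d}$. We ask how much is lost in this bound, and we prove that for every number field the loss is at most an absolute constant factor. More generally, we find the order of magnitude of the best constant for $m$ linear forms in $n$ variables over $K$, as $K$ varies. Our bounds are also uniform in $m$ and $n$. For $K=\Q$ they show that the constant of simultaneous approximation in dimension $m$ is at least an absolute multiple of $2^{-m}/(m^2\log 2m)$.
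\end{abstract}

\maketitle

\section{Introduction}

Throughout, $K$ is a number field with degree $d$, discriminant $\Delta_K$, ring of integers $O_K$, and $s$ complex places. Minkowski's convex body theorem attaches to $K$ the number
\begin{equation*}
c_K=(2/\pi)^{s/d}\,|\Delta_K|^{1/2d}.
\end{equation*}
Let $A=K\otimes_\Q\R=\prod_{v|\infty}K_v$. For a vector $x$ with entries in $A$, let $\|x\|$ be the largest absolute value of an entry of $x$ at an archimedean place. Given positive integers $m$ and $n$, we put $N=m+n$ and
\begin{equation*}
\gamma_K(m,n)=\sup_\theta\ \liminf_{\substack{q\in O_K^n\\ \|q\|\to\infty}}\ \min_{p\in O_K^m}\ \|\theta q-p\|^m\,\|q\|^n ,
\end{equation*}
where $\theta$ runs over the $m\times n$ matrices with entries in $A$. The number $\gamma_K(1,1)$ is the \emph{Hurwitz constant} of $K$, and $\gamma_\Q(m,1)$ is the constant of simultaneous approximation in dimension $m$. The following bound is classical.

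\begin{theorem}\label{upper}
We have $\gamma_K(m,n)\le c_K^N$.
\end{theorem}

The problem of finding these constants goes back to Hurwitz \cite{hurwitz}, who proved that $\gamma_\Q(1,1)=1/\sqrt5$. Ford \cite{ford} obtained the value $1/\sqrt3$ for $\Q(\sqrt{-1})$, and the Hurwitz constants of several other imaginary quadratic fields of small discriminant are known (see \cite{perron} and \cite{vulakh}). But even $\gamma_\Q(2,1)$ has not been determined. For general fields one therefore asks for the order of magnitude.

\begin{question}\label{question}
Does Theorem \ref{upper} give the true dependence on the field? That is, is $\gamma_K(m,n)/c_K^N$ bounded below by a positive number that depends only on $m$ and $n$?
\end{question}

Badly approximable numbers and linear forms over general number fields were constructed by Burger \cite{burger}, Hattori \cite{hattori}, and Einsiedler, Ghosh and Lytle \cite{egl}. Their results show that the exponent in Dirichlet's theorem is best possible in a given field. We know of no earlier lower bound that matches Theorem \ref{upper} as $K$ ranges over all number fields.

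We show that the answer to Question \ref{question} is yes.

\begin{theorem}\label{main}
There is an absolute constant $c_0>0$ such that, for every number field $K$ and all positive integers $m$ and $n$,
\begin{equation}\label{mainineq}
\gamma_K(m,n)\ge\biggl(\frac{c_0}{d^2\,mnN\log(dN)}\biggr)^{1/d}\Bigl(\frac{c_K}{2}\Bigr)^{N}.
\end{equation}
\end{theorem}

Two special cases deserve to be stated separately.

\begin{corollary}\label{corhurwitz}
There is an absolute constant $c_1>0$ such that every number field $K$ satisfies
\begin{equation*}
c_1|\Delta_K|^{1/d}\le\gamma_K(1,1)\le|\Delta_K|^{1/d}.
\end{equation*}
As $d\to\infty$ we have $\bigl(\tfrac14-o(1)\bigr)c_K^2\le\gamma_K(1,1)\le c_K^2$, uniformly in $K$.
\end{corollary}

Indeed, for fixed $m$ and $n$ the first factor on the right of \eqref{mainineq} is positive and tends to $1$ as $d\to\infty$, so it is bounded away from $0$. This answers Question \ref{question}. The corollary follows because $2/\pi\le c_K^2|\Delta_K|^{-1/d}\le1$.

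The second case is $K=\Q$ and $n=1$, where $c_K=1$.

\begin{corollary}\label{corsimult}
There is an absolute constant $c_2>0$ such that, for all $m\ge1$,
\begin{equation*}
\gamma_\Q(m,1)\ge\frac{c_2\,2^{-m}}{m^2\log 2m}.
\end{equation*}
\end{corollary}

The best earlier lower bounds known to us for $\gamma_\Q(m,1)$ are algebraic (see \cite[Section 2.23]{finch} for a survey). Furtw\"angler \cite{furtwangler} proved that $\gamma_\Q(m,1)\ge|\Delta_F|^{-1/2}$ for every field $F$ of degree $m+1$ with a real place. Cassels \cite{cassels} improved this by a geometric factor, which was later estimated by Krass \cite{krass}. These bounds have the shape $c^m$ only when $F$ has bounded root discriminant. Whatever field is used, the discriminant bounds in \cite{odlyzko} show that $|\Delta_F|^{-1/2}<4.7^{-m}$ for large $m$.

Theorem \ref{main} is a special case of a result for more general norms. We give $A$ the product of Lebesgue measure at the real places and twice Lebesgue measure at the complex places. Then $O_K$ has covolume $|\Delta_K|^{1/2}$. For $x$ in $A^k$ we write $|x|$ for the largest of the Euclidean lengths of its components $x_v\in K_v^k$.

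\begin{theorem}\label{general}
Let $\Phi$ and $\Psi$ be norms on the real vector spaces $A^m$ and $A^n$. Suppose that each of them lies between $(dN)^{-1}|\cdot|$ and $dN|\cdot|$, and let $V$ be the product of the volumes of their unit balls. Then there is an $m\times n$ matrix $\theta$ over $A$ such that
\begin{equation}\label{generalineq}
V\,\Phi(\theta q-p)^{dm}\,\Psi(q)^{dn}\ge\frac{c_0\,|\Delta_K|^{N/2}}{d^2\,mnN\log(dN)}
\end{equation}
for all but finitely many $q$ in $O_K^n$ and all $p$ in $O_K^m$. The constant $c_0>0$ is absolute.
\end{theorem}

Apart from the denominator, \eqref{generalineq} is what the Minkowski--Hlawka theorem gives for a single product of two balls. Here one lattice avoids an infinite family of such products, whose union has infinite volume. The factor $2^N$ between Theorems \ref{upper} and \ref{main} is the familiar gap between the theorems of Minkowski and Hlawka. We do not close it, and in particular we do not determine the exponential rate of $\gamma_\Q(m,1)$.

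The proof uses Dani's correspondence \cite{dani} between badly approximable matrices and bounded orbits of lattices, which was used over number fields in \cite{egl}. The idea of producing bounded orbits from mixing is due to Kleinbock and Margulis \cite{km}. Broderick and Kleinbock \cite{bk} and Simmons \cite{simmons} used mixing to estimate the Hausdorff dimension of the set of real matrices with a given small approximation constant, for fixed $m$ and $n$. The usual estimates for the equidistribution of the orbits that start near a given lattice depend on the field. Our new step is to use mixing only in mean square, where its rate is absolute, and to add the rare lattices that equidistribute badly to the set that must be avoided. The argument ends with an induction taken from Peres and Schlag \cite{ps}.

Section \ref{examples} contains examples, and Section \ref{lemmas} contains the construction of orbits that avoid a small set. Theorem \ref{general} is proved in Section \ref{proofgeneral}, and Theorems \ref{upper} and \ref{main} in Section \ref{proofmain}.

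\section{Examples}\label{examples}

\subsection{The golden ratio.}
Suppose that $\sqrt5\notin K$, and let every component of $\theta\in A$ be $\frac12(1+\sqrt5)$. If $p$ and $q\ne0$ are in $O_K$, then $p^2-pq-q^2$ is a nonzero algebraic integer. It has absolute value at least $1$ at some archimedean place, and so
\begin{equation*}
\|\theta q-p\|\bigl(\sqrt5\,\|q\|+\|\theta q-p\|\bigr)\ge1 .
\end{equation*}
Hence $\liminf\|q\|\,\|\theta q-p\|\ge1/\sqrt5$, and Fibonacci numbers show that equality holds. Thus the number that is extremal over $\Q$ has the same constant in all these fields. By Corollary \ref{corhurwitz} it is far from extremal once the root discriminant is large.

\subsection{Imaginary quadratic and cyclotomic fields.}
If $K$ is imaginary quadratic then $A=\C$. Corollary \ref{corhurwitz} provides a complex number $z$ such that
\begin{equation*}
\Bigl|z-\frac pq\Bigr|\ge\frac{c_1|\Delta_K|^{1/2}}{2|q|^2}
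\end{equation*}
for all $p$ and $q$ in $O_K$ with $|q|$ sufficiently large. If $K$ is the cyclotomic field of conductor $2d$, where $d\ge2$ is a power of $2$, then $|\Delta_K|=d^d$ and $c_K^2=2d/\pi$. In this case
\begin{equation*}
\bigl(1-o(1)\bigr)\frac d{2\pi}\le\gamma_K(1,1)\le\frac{2d}{\pi}.
\end{equation*}

\subsection{The Euclidean norm.}
Let $K=\Q$ and $n=1$, and let $v_m$ be the volume of the unit ball in $\R^m$. By Theorem \ref{general} there is a vector $\theta$ in $\R^m$ with
\begin{equation}\label{euclid}
\liminf_{q\to\infty}\ \min_{p\in\Z^m}\ q\,|q\theta-p|^m\ge\frac{c_0}{2v_m\,m(m+1)\log(m+1)} .
\end{equation}
Conversely, suppose that the left side of \eqref{euclid} exceeds $R^{m+1}$. For large $T$ the unimodular lattice of points $\bigl(T(q\theta-p),T^{-m}q\bigr)$ then has no nonzero point of length less than $R$. It gives a sphere packing of density $v_{m+1}(R/2)^{m+1}$. So an exponential improvement of \eqref{euclid} would be an exponential improvement of the Minkowski--Hlawka bound for lattice packings of spheres.

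\section{Lemmas}\label{lemmas}

We fix $K$, $m$ and $n$, and we put
\begin{equation*}
D=dN,\quad \nu=dmn,\quad \delta=\frac1{100D^3},\quad r=\delta^2,\quad \sigma=\frac\delta D .
\end{equation*}
Then $D\ge2$ and $\nu\le D^2/4$. The letters $C_0,C_1,C_2,C_3$ denote positive absolute constants.

For a matrix $g$ over $A$ we write $|g|$ for the largest of the Euclidean operator norms of its components. We identify the space of $m\times n$ matrices over $A$ with $\R^\nu$ by taking real and imaginary parts of the entries, and we write $|\xi|_2$ for the Euclidean norm on $\R^\nu$. Each coordinate of $\xi$ is at most $|\xi|$ in absolute value, and $|\xi|\le|\xi|_2$. We use the cubes
\begin{equation*}
\Omega=[0,\sigma]^\nu\quad\text{and}\quad \Omega'=\Bigl[-\frac\sigma{4\nu},\,\sigma+\frac\sigma{4\nu}\Bigr]^\nu .
\end{equation*}
We have $|\xi|\le\delta/2$ on $\Omega$, $|\xi|\le\delta$ on $\Omega'$, and $\vol\Omega'\le2\vol\Omega$.

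Let $G=\SL_N(A)=\prod_{v|\infty}\SL_N(K_v)$, and let $X=G/\SL_N(O_K)$ be the space of lattices $gO_K^N$ in $A^N$ with $g$ in $G$. It carries a $G$-invariant probability measure $\mu$. For real $t$ and an $m\times n$ matrix $\xi$ over $A$ we define elements of $G$ by
\begin{equation*}
a_t=\begin{pmatrix}2^{tn/N}I_m&0\\0&2^{-tm/N}I_n\end{pmatrix}
\quad\text{and}\quad
u(\xi)=\begin{pmatrix}I_m&\xi\\0&I_n\end{pmatrix}.
\end{equation*}
They satisfy $a_tu(\xi)a_{-t}=u(2^t\xi)$.

We need two known results. The first is Siegel's mean value theorem \cite{siegel}, as extended to number fields by Weil \cite{weil}.

\begin{theorem}\label{mean}
For every Borel set $B\subseteq A^N$,
\begin{equation*}
\int_X\#\{z\in\Lambda\cap B:z\ne0\}\dmu(\Lambda)=|\Delta_K|^{-N/2}\vol B .
\end{equation*}
\end{theorem}

The second is a spectral gap that does not depend on the field. Fix one archimedean place $w$. Let $H$ be the copy of $\SL_2(\R)$ in the factor $\SL_N(K_w)$ that acts on the first and last coordinates, and let $\kappa_\omega\in H$ be the rotation through the angle $\omega$. Let $\pi$ be the unitary representation of $G$ on the functions in $L^2(X)$ with mean zero.

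\begin{theorem}\label{gap}
Let $f$ and $f'$ be functions in $L^2(X)$ with mean zero, each an eigenvector for all the rotations $\kappa_\omega$. If $b=\diag(\lambda,\lambda^{-1})\in H$ and $\lambda\ge1$, then
\begin{equation*}
|\langle\pi(b)f,f'\rangle|\le C_0\lambda^{-2/5}\|f\|_{L^2}\|f'\|_{L^2}.
\end{equation*}
\end{theorem}

Since the uniformity of $C_0$ is essential, we recall how this follows from the literature. The point is that the restriction of $\pi\otimes\pi$ to $H$ is tempered.

If $N\ge3$ then $H$ lies in a subgroup $H\ltimes\R^2$ of $\SL_N(K_w)$. The lattice $\SL_N(O_K)$ is irreducible, so by Moore's theorem \cite{moore} no nonzero vector of $\pi$ is fixed by $\R^2$. Hence the restriction of $\pi$ to $H$ is already tempered \cite[Chapter V, Theorem 3.3.1]{howetan}.

If $N=2$ then $\pi$ consists of the continuous spectrum, which is tempered, and the cuspidal spectrum, which comes from cusp forms on $\GL_2$ \cite{ll}. We apply the bounds toward the Ramanujan conjecture of Gelbart and Jacquet \cite{gj}, in the sharper form of Blomer and Brumley \cite{bb}. These hold over every number field. They show that at $w$ each irreducible constituent of $\pi$ has a dense set of vectors with matrix coefficients in $L^4$. So $\pi\otimes\pi$ is tempered for $\SL_2(K_w)$, and therefore for its closed subgroup $H$.

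In both cases we apply \cite[Theorem 2]{chh} to the eigenvectors $f\otimes f$ and $f'\otimes f'$. This gives $|\langle\pi(b)f,f'\rangle|^2\le\Xi(b)\|f\|_{L^2}^2\|f'\|_{L^2}^2$, where $\Xi$ is the Harish-Chandra function of $\SL_2(\R)$. Finally, $\Xi(b)\ll\lambda^{-1}(1+\log\lambda)$.

\medskip

We now introduce neighborhoods in $X$. For $g$ in $G$ put
\begin{equation*}
\ell(g)=\log\bigl(1+\max\{|g-I|,\,|g^{-1}-I|\}\bigr).
\end{equation*}
Then $\ell(g^{-1})=\ell(g)$, $\ell(gh)\le\ell(g)+\ell(h)$, and $\ell(u(\xi))\le|\xi|$. If $\ell(g)\le1$ then $|g-I|\le2\ell(g)$. For any set $Y\subseteq X$ and any $\tau>0$ we define
\begin{equation*}
\dist(\Lambda,Y)=\inf\{\ell(g):g\Lambda\in Y\}
\quad\text{and}\quad
Y[\tau]=\{\Lambda:\dist(\Lambda,Y)<\tau\}.
\end{equation*}
The set $Y[\tau]$ is open, and $Y[\tau][\tau']\subseteq Y[\tau+\tau']$. The continuous function
\begin{equation*}
f_Y(\Lambda)=\max\{0,\,1-r^{-1}\dist(\Lambda,Y)\}
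\end{equation*}
equals $1$ on $Y$, is at least $\frac12$ on $Y[r/2]$, and vanishes outside $Y[r]$. It satisfies
\begin{equation}\label{lipschitz}
|f_Y(g\Lambda)-f_Y(\Lambda)|\le r^{-1}\ell(g).
\end{equation}

\begin{lemma}\label{doubling}
Put $M=(8/r)^{dN^2}$. For every $Z\subseteq X$ we have
\begin{equation*}
\mu(Z[3\delta])\le M\mu(Z[r/2]).
\end{equation*}
\end{lemma}

\begin{proof}
Let $T=\{g\in G:\ell(g)<3\delta\}$. Its elements satisfy $|g-I|\le6\delta$ and $|g^{-1}|\le2$. Choose a maximal subset $\{g_i\}$ of $T$ with $|g_i-g_j|\ge r/4$ for $i\ne j$. The space of $N\times N$ matrices over $A$ has real dimension $dN^2$. In it the open balls of radius $r/8$ about the $g_i$ are disjoint and lie in a ball of radius $1$. So the subset has at most $M$ elements.

If $g$ is in $T$ then $|g-g_i|<r/4$ for some $i$. Both $g_i^{-1}g$ and $g^{-1}g_i$ are then at distance less than $r/2$ from $I$, and so $\ell(g_i^{-1}g)<r/2$. Hence the sets $g_iZ[r/2]$ cover $Z[3\delta]$, and each of them has measure $\mu(Z[r/2])$.
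\end{proof}

\begin{lemma}\label{correlation}
Let $Y$ and $Z$ be subsets of $X$, let $k\ge0$, and let $|\xi|\le1$. Then
\begin{multline*}
\int_Xf_Y\bigl(a_ku(\xi)\Lambda\bigr)f_Z(\Lambda)\dmu(\Lambda)\\
\le\int_Xf_Y\dmu\int_Xf_Z\dmu+C_1r^{-2}2^{-k/5}\bigl(\mu(Y[r])\,\mu(Z[r])\bigr)^{1/2}.
\end{multline*}
\end{lemma}

\begin{proof}
Put $F(\Lambda)=f_Z(u(-\xi)\Lambda)$. The integral on the left is $\int f_Y(a_k\Lambda)F(\Lambda)\dmu(\Lambda)$. Write
\begin{equation*}
F-\int_XF\dmu=\sum_{j\in\Z}F_j,\quad\text{where}\quad\pi(\kappa_\omega)F_j=e^{ij\omega}F_j .
\end{equation*}
Since $|\kappa_\omega-I|\le|\omega|$ and $|u(\pm\xi)|\le2$, we have $\ell\bigl(u(-\xi)\kappa_\omega u(\xi)\bigr)\le4|\omega|$. By \eqref{lipschitz} the function $F(\kappa_\omega\Lambda)-F(\Lambda)$ is bounded by $4|\omega|/r$. It vanishes outside a set of measure at most $2\mu(Z[r])$. Therefore
\begin{equation*}
\sum_j|e^{ij\omega}-1|^2\|F_j\|_{L^2}^2\le32\,\omega^2r^{-2}\mu(Z[r]).
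\end{equation*}
We divide by $\omega^2$ and let $\omega\to0$. Fatou's lemma gives $\sum j^2\|F_j\|_{L^2}^2\le32r^{-2}\mu(Z[r])$. We also have $\|F_0\|_{L^2}^2\le\mu(Z[r])$, and so by Cauchy's inequality
\begin{equation}\label{sobolev}
\sum_j\|F_j\|_{L^2}\le12\,r^{-1}\mu(Z[r])^{1/2}.
\end{equation}
The same bound, with $Y$ in place of $Z$, holds for the components of $f_Y$.

Let $b=\diag(2^{k/2},2^{-k/2})\in H$. At the place $w$ the first and last entries of the diagonal matrix $b^{-1}a_k$ are both $2^{k(n-m)/2N}$. Hence $b^{-1}a_k$ commutes with $H$, and $\pi(b^{-1}a_k)F_j$ is an eigenvector for the rotations with the same norm as $F_j$. We apply Theorem \ref{gap} to this vector and to each component of $f_Y$. Summing by means of \eqref{sobolev}, we obtain the lemma with $C_1=144C_0$.
\end{proof}

For an open set $Y\subseteq X$, a lattice $\Lambda$ in $X$, and $k\ge0$, we define
\begin{equation*}
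P_k(Y,\Lambda)=\frac{\vol\{\xi\in\Omega:a_ku(\xi)\Lambda\in Y\}}{\vol\Omega}.
\end{equation*}
We define $P_k'(Y,\Lambda)$ in the same way with $\Omega'$ in place of $\Omega$. These proportions are stable under a small change of $\Lambda$, however large $k$ may be.

\begin{lemma}\label{stable}
If $\Lambda=g\Lambda'$ and $\ell(g)<r$, then $P_k'(Y[\delta],\Lambda')\ge\frac14P_k(Y,\Lambda)$.
\end{lemma}

\begin{proof}
Put $\ep=2r$ and write $g$ in blocks as $\bigl(\begin{smallmatrix}g_1&g_2\\g_3&g_4\end{smallmatrix}\bigr)$. Each of $g_1-I$, $g_2$, $g_3$ and $g_4-I$ has norm at most $\ep$. For $\xi$ in $\Omega$ we set
\begin{equation*}
\alpha_\xi=g_1+\xi g_3,\qquad \xi'=\alpha_\xi^{-1}(g_2+\xi g_4),\qquad \beta_\xi=g_4-g_3\xi' .
\end{equation*}
Here $|\alpha_\xi-I|\le2\ep$, so $\alpha_\xi$ is invertible and $|\alpha_\xi^{-1}|\le2$. From
\begin{equation*}
\xi'-\xi=\alpha_\xi^{-1}\bigl(g_2+\xi(g_4-I)+(I-\alpha_\xi)\xi\bigr)
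\end{equation*}
we get $|\xi'-\xi|\le8\ep\le\sigma/(4\nu)$. Thus $\xi'$ lies in $\Omega'$, and $|\beta_\xi-I|\le2\ep$.

Multiplying out, we find that
\begin{equation*}
a_ku(\xi)g=h\,a_ku(\xi'),\quad\text{where}\quad h=\begin{pmatrix}\alpha_\xi&0\\2^{-k}g_3&\beta_\xi\end{pmatrix}.
\end{equation*}
In particular $h$ is in $G$. We have $|h-I|\le3\ep$, and so $\ell(h)\le6\ep<\delta$. It follows that
\begin{equation}\label{transfer}
a_ku(\xi)\Lambda\in Y\quad\text{implies}\quad a_ku(\xi')\Lambda'\in Y[\delta].
\end{equation}

For $\xi$ and $\zeta$ in $\Omega$ we have $\alpha_\xi=\alpha_\zeta+(\xi-\zeta)g_3$, and therefore
\begin{equation*}
\alpha_\xi(\xi'-\zeta')=(\xi-\zeta)\beta_\zeta .
\end{equation*}
This gives $|\xi-\zeta|_2\le(1+2\ep)(1+4\ep)|\xi'-\zeta'|_2$. So the map $\xi\mapsto\xi'$ is injective, and it decreases volumes by a factor of at most $e^{6\ep\nu}\le2$. The lemma now follows from \eqref{transfer} and the inequality $\vol\Omega'\le2\vol\Omega$.
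\end{proof}

Next we show that only very few lattices send too many of their translates into a small set.

\begin{lemma}\label{rare}
Let $0<\eta\le1$ and $k\ge0$. Let $Y\subseteq X$ be an open set with $\mu(Y[2\delta])\le\eta/8$, and put $Z=\{\Lambda:P_k(Y,\Lambda)>\eta\}$. Then
\begin{equation*}
\mu(Z[3\delta])\le\eta^{-1}D^{C_2dN^2}2^{-2k/5}.
\end{equation*}
\end{lemma}

\begin{proof}
Write $Q=\int f_Z\dmu$. By Lemma \ref{stable} we have $P_k'(Y[\delta],\Lambda)\ge\eta/4$ for every $\Lambda$ in $Z[r]$. Hence
\begin{equation*}
\frac{\eta Q}4\le\frac1{\vol\Omega'}\int_{\Omega'}\int_Xf_{Y[\delta]}\bigl(a_ku(\xi)\Lambda\bigr)f_Z(\Lambda)\dmu(\Lambda)\,\mathrm d\xi .
\end{equation*}
As $Y[\delta][r]\subseteq Y[2\delta]$, Lemma \ref{correlation} bounds the right side by
\begin{equation*}
\frac{\eta Q}8+C_1r^{-2}2^{-k/5}\eta^{1/2}\mu(Z[3\delta])^{1/2}.
\end{equation*}
On the other hand, Lemma \ref{doubling} gives $Q\ge\frac12\mu(Z[r/2])\ge\mu(Z[3\delta])/(2M)$. Together these inequalities show that
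\begin{equation*}
\mu(Z[3\delta])\le\eta^{-1}\bigl(16C_1Mr^{-2}\bigr)^22^{-2k/5}.
\end{equation*}
This has the required form because $r^{-1}=10^4D^6$ and $D\ge2$.
\end{proof}

For the rest of the paper we fix a positive integer $J$ and a number $\eta$ with
\begin{equation}\label{choiceJ}
256J^2D^{C_2dN^2}\le2^{2J/5},\qquad J\le C_3dN^2\log D,\qquad \eta=\frac1{4J}.
\end{equation}
This is possible when $C_3$ is large enough. For $k=J$ the bound in Lemma \ref{rare} is then at most $\eta/16$.

\begin{lemma}\label{closure}
Suppose that $E\subseteq X$ satisfies $\mu(E[4\delta])\le\eta/16$. Then there are a set $S\subseteq X$ containing $E[\delta]$ and an integer $k_0\ge0$ such that
\begin{equation}\label{closed}
P_J(S[\delta],\Lambda)\le\e	ta\quad\text{for all $\Lambda\notin S$,}
\end{equation}
and
\begin{equation}\label{start}
P_k(S[\delta],O_K^N)\le\eta\quad\text{for all $k\ge k_0$.}
\end{equation}
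\end{lemma}

\begin{proof}
Define
\begin{equation*}
S_0=E[\delta]\quad\text{and}\quad S_{i+1}=S_0\cup\{\Lambda:P_J(S_i[\delta],\Lambda)>\eta\}.
\end{equation*}
By induction these sets increase with $i$. We claim that $\mu(S_i[3\delta])\le\eta/8$ for all $i$. By hypothesis $\mu(S_0[3\delta])\le\eta/16$. If the claim holds for $i$, then Lemma \ref{rare} applies with $Y=S_i[\delta]$ and $k=J$. It gives $\mu(S_{i+1}[3\delta])\le\eta/16+\eta/16$, and the claim is proved.

Let $S=\bigcup S_i$. For each $\tau$ the set $S[\tau]$ is the increasing union of the sets $S_i[\tau]$, and so $\mu(S[3\delta])\le\eta/8$. If $P_J(S[\delta],\Lambda)>\eta$ then $P_J(S_i[\delta],\Lambda)>\eta$ for some $i$, and $\Lambda$ lies in $S_{i+1}$. This proves \eqref{closed}.

Now let $Z_k=\{\Lambda:P_k(S[\delta],\Lambda)>\eta\}$. Lemma \ref{rare} shows that $\mu(Z_k[3\delta])\to0$ as $k\to\infty$. If $O_K^N$ lies in $Z_k$, then $Z_k[3\delta]$ contains the nonempty open set $\{O_K^N\}[3\delta]$, whose measure is positive and independent of $k$. This cannot happen for large $k$, and \eqref{start} follows.
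\end{proof}

The integer $k_0$ may depend on $K$. It affects only the finite set of exceptions in Theorem \ref{general}.

\begin{lemma}\label{avoid}
Suppose that $E\subseteq X$ satisfies $\mu(E[4\delta])\le1/(64J)$. Then there are a matrix $\theta$ in $\Omega$ and an integer $k_0\ge0$ such that $a_ku(\theta)O_K^N\notin E$ for every integer $k\ge k_0$.
\end{lemma}

\begin{proof}
Let $S$ and $k_0$ be given by Lemma \ref{closure}, and write $\Lambda_k(\theta)=a_ku(\theta)O_K^N$. For each integer $k\ge0$ we divide $\Omega$ into $2^{k\nu}$ closed cubes $\theta_0+2^{-k}\Omega$, which we call the cubes of level $k$. For $j\ge0$ we have
\begin{equation}\label{zoom}
\Lambda_{k+j}(\theta_0+2^{-k}\xi)=a_ju(\xi)\Lambda_k(\theta_0).
\end{equation}
We say that the cube $\theta_0+2^{-k}\Omega$ is \emph{rejected} if $k\ge k_0$ and $\Lambda_k(\theta_0)$ lies in $S$.

Taking $j=0$ in \eqref{zoom}, we see that $\Lambda_k(\theta)\in S[\delta]$ for every $\theta$ in a rejected cube of level $k$. This has two consequences. By \eqref{start}, the rejected cubes of any one level fill a proportion at most $\eta$ of $\Omega$. By \eqref{closed} and \eqref{zoom}, if a cube of level $k\ge k_0$ is not rejected, then the rejected cubes of level $k+J$ fill a proportion at most $\eta$ of it.

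For all integers $k<k_0$ put $\Omega_k=\Omega$. For $k\ge k_0$ let $\Omega_k$ be the union of the cubes of level $k$ that lie in $\Omega_{k-1}$ and are not rejected. Put $\omega_k=\vol\Omega_k/\vol\Omega$. We have $\Omega_{k-1}\subseteq\Omega_{k-J}$. Using the first consequence when $k-J<k_0$, and the second otherwise, we obtain
\begin{equation}\label{recursion}
\omega_k\ge\omega_{k-1}-\eta\,\omega_{k-J}.
\end{equation}
We claim that $\omega_k\ge(1-2\eta)\omega_{k-1}$ for all $k$. This is clear for $k<k_0$. If it holds for all indices less than $k$, then
\begin{equation*}
\omega_{k-1}\ge(1-2\eta)^{J-1}\omega_{k-J}\ge(1-2\eta J)\,\omega_{k-J}=\tfrac12\omega_{k-J},
\end{equation*}
and the claim for $k$ follows from \eqref{recursion}.

Thus the decreasing compact sets $\Omega_k$ are nonempty, and they have a common point $\theta$. Let $k\ge k_0$. Then $\theta$ lies in a cube $\theta_0+2^{-k}\Omega$ that is not rejected. If $\Lambda_k(\theta)$ were in $E$, then by \eqref{zoom} the lattice $\Lambda_k(\theta_0)$ would be in $E[\delta]\subseteq S$, and the cube would be rejected. Hence $\Lambda_k(\theta)\notin E$.
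\end{proof}

\section{Proof of Theorem \ref{general}}\label{proofgeneral}

Define $\rho>0$ by
\begin{equation}\label{choicerho}
V\rho^D=\frac{N\,|\Delta_K|^{N/2}}{384\,\nu J}.
\end{equation}
For $z=(x,y)$ in $A^m\times A^n$ put $\Theta(z)=\max\{\Phi(x),\Psi(y)\}$. Let
\begin{equation*}
B=\{z\in A^N:\Theta(a_tz)<\rho\text{ for some }t\in[0,1]\},
\end{equation*}
and let $E$ be the set of lattices in $X$ that have a nonzero point in $B$. We show that $E$ satisfies the hypothesis of Lemma \ref{avoid}.

First we compute the volume of $B$. The map that sends $z$ to
\begin{equation*}
(U,W)=\bigl((\Phi(x)/\rho)^{dm},\ (\Psi(y)/\rho)^{dn}\bigr)
\end{equation*}
carries volume to $V\rho^D$ times Lebesgue measure on the positive quadrant. Put $\lambda=2^{\nu/N}$. The matrix $a_t$ multiplies $U$ by $\lambda^t$ and $W$ by $\lambda^{-t}$. So $B$ is described by the inequalities $U<1$, $W<\lambda$ and $UW<1$. Since $\nu/N\ge\frac12$, we get
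\begin{equation}\label{volumeB}
\vol B=(1+\log\lambda)V\rho^D\le\frac{3\nu}NV\rho^D .
\end{equation}

Next suppose that $\ell(g)<4\delta$ and $0\le t\le1$. Then $|g-I|\le8\delta$ and $|a_t|\,|a_{-t}|\le2$, so $h=a_tga_{-t}$ satisfies $|h-I|\le16\delta$. Our assumption on the norms gives $\Theta(z)\le D|z|$ and $|z|\le\sqrt2D\,\Theta(z)$. Therefore
\begin{equation*}
\Theta(a_tgz)=\Theta(ha_tz)\le\bigl(1+16\sqrt2\,\delta D^2\bigr)\Theta(a_tz)\le\Bigl(1+\frac1{2D}\Bigr)\Theta(a_tz).
\end{equation*}
It follows that every lattice in $E[4\delta]$ has a nonzero point in $\bigl(1+\frac1{2D}\bigr)B$. The space $A^N$ has real dimension $D$, so this set has volume at most $2\vol B$. By Theorem \ref{mean}, \eqref{volumeB} and \eqref{choicerho},
\begin{equation*}
\mu(E[4\delta])\le\frac{6\nu V\rho^D}{N|\Delta_K|^{N/2}}=\frac1{64J}.
\end{equation*}

Let $\theta$ and $k_0$ be given by Lemma \ref{avoid}. The lattice $u(\theta)O_K^N$ consists of the points $(\theta q-p,q)$ with $p$ in $O_K^m$ and $q$ in $O_K^n$. By the definition of $E$, for every real $t\ge k_0$ and every $(p,q)\ne0$ we have
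\begin{equation}\label{allt}
\max\bigl\{2^{tn/N}\Phi(\theta q-p),\ 2^{-tm/N}\Psi(q)\bigr\}\ge\rho .
\end{equation}
All but finitely many $q$ satisfy $\Psi(q)=2^{t_0m/N}\rho$ with some $t_0\ge k_0$. For such $q$ and for $t>t_0$, the second term in \eqref{allt} is less than $\rho$, so the first is at least $\rho$. Letting $t$ decrease to $t_0$, we find that $\Phi(\theta q-p)\ge2^{-t_0n/N}\rho$ for every $p$. Hence, by \eqref{choicerho} and \eqref{choiceJ},
\begin{equation*}
V\,\Phi(\theta q-p)^{dm}\,\Psi(q)^{dn}\ge V\rho^D\ge\frac{|\Delta_K|^{N/2}}{384\,C_3\,d^2mnN\log D}.
\end{equation*}
This is \eqref{generalineq} with $c_0=1/(384C_3)$.

\section{Proofs of Theorem \ref{upper} and Theorem \ref{main}}\label{proofmain}

Take $\Phi$ and $\Psi$ to be the norm $\|\cdot\|$. It lies between $N^{-1/2}|\cdot|$ and $|\cdot|$, so Theorem \ref{general} applies. The unit ball of $\|\cdot\|$ in $A$ has volume $2^{d-2s}(2\pi)^s=2^d(\pi/2)^s$. Therefore
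\begin{equation}\label{boxvolume}
V^{-1}|\Delta_K|^{N/2}=(c_K/2)^{dN}.
\end{equation}
We divide \eqref{generalineq} by $V$ and take $d$th roots. This gives \eqref{mainineq} and proves Theorem \ref{main}.

For completeness we include the standard proof of Theorem \ref{upper}. Let $\theta$ be any $m\times n$ matrix over $A$. If $\theta q=p$ for some $p$ in $O_K^m$ and some $q\ne0$ in $O_K^n$, then the multiples of $(p,q)$ show that the lower limit for $\theta$ is $0$. Assume that this does not happen. For large $T$ define $\ep>0$ by $\ep^mT^n=c_K^N$. By \eqref{boxvolume}, the compact convex body given by $\|x\|\le\ep$ and $\|y\|\le T$ has volume $2^{dN}|\Delta_K|^{N/2}$. Minkowski's theorem, applied to the lattice $u(\theta)O_K^N$, gives $(p,q)\ne0$ with
\begin{equation*}
\|\theta q-p\|\le\ep\quad\text{and}\quad\|q\|\le T .
\end{equation*}
As $T\to\infty$ we have $\ep\to0$, and our assumption forces $\|q\|\to\infty$. Each of these pairs satisfies $\|\theta q-p\|^m\|q\|^n\le c_K^N$, and Theorem \ref{upper} follows.

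\end{document}
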